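# Non-vanishing of GL(2) L-functions in anticyclotomic towers without self-duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\pi$ be a Bianchi cusp form of even weight and $S$ a finite set of primes. We prove that $L(1/2,\pi\otimes\chi)\ne0$ for all but finitely many anticyclotomic characters $\chi$ unramified outside $S$, unless the functional equation forces vanishing. We do not assume that $\pi$ is a base change or is conjugate self-dual. We also prove a version over every CM field, and a version modulo almost every prime.

## 1. Introduction

Let $F$ be a totally real field of degree $d$. Let $K/F$ be a totally imaginary quadratic extension, with ring of integers $\mathcal O$ and conjugation $c$, also written as a bar.

A *ring class character* is a character of $\mathbb A_K^\times/K^\times K_\infty^\times\mathbb A_F^\times$. Its conductor has the form $\mathfrak c\mathcal O$ with $\mathfrak c\subset\mathcal O_F$, and we call $\mathfrak c$ the conductor. The characters of conductor dividing $\mathfrak c$ form the dual $X_{\mathfrak c}$ of
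$$G_{\mathfrak c}=\mathbb A_{K,f}^\times/K^\times\mathbb A_{F,f}^\times\widehat{\mathcal O}_{\mathfrak c}^\times,\qquad \mathcal O_{\mathfrak c}=\mathcal O_F+\mathfrak c\mathcal O .$$
For a finite set $S$ of primes of $F$, let $X_S$ be the union of the $X_{\mathfrak c}$ with $\mathfrak c$ supported on $S$. Its dual $G_S$ is topologically finitely generated.

Throughout, $\pi$ is a cuspidal automorphic representation of $\mathrm{GL}_2(\mathbb A_K)$ whose central character $\omega$ has finite order. We use three terms.

- $\pi$ has *weight $k$*, with $k\ge2$ even, if its parameter at every infinite place is $(z/\bar z)^{(k-1)/2}\oplus(z/\bar z)^{-(k-1)/2}$.
- $\pi$ is *conjugate self-dual* if $\pi^c\cong\pi^\vee$.
- A ring class character $\chi$ is *admissible* unless $\pi$ is conjugate self-dual and $\varepsilon(1/2,\pi\otimes\chi)=-1$. In that excluded case the central value vanishes trivially.

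### Previous results

Rohrlich [Ro1] proved generic non-vanishing in anticyclotomic towers for CM elliptic curves. For forms coming from $F$, Mazur's conjecture on generic non-vanishing was proved by Vatsal [Va], Cornut [Co] and Cornut–Vatsal [CV]. These proofs use CM points and the formulas of Waldspurger and Gross–Zagier, so they require conjugate self-duality.

Van Order [VO] formulated a conjecture of Mazur–Greenberg type that includes non-self-dual twists. Her preprints treat cases of it for forms coming from $F$.

For general $\pi$, Rohrlich [Ro2] found infinitely many non-vanishing twists, but not in a prescribed tower. Kwon–Sun [KS] and Xu [Xu] treat towers ramified at one totally split prime. In such towers over imaginary quadratic fields, Kwon [Kw] proves non-vanishing modulo a positive-density set of primes.

In those towers a family of size $Q$ has conductor about $Q^2$. In the anticyclotomic tower the conductor is about $Q^4$. I know of no earlier result in this tower for a general $\pi$ that does not come from $F$. Namikawa [Na, §1] records that anticyclotomic non-vanishing modulo a prime was unknown for such $\pi$.

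### New results

**Theorem 1.** *Let $K$ be imaginary quadratic, let $\pi$ have weight $k$, and let $S$ be any finite set of primes. Then $L(1/2,\pi\otimes\chi)\neq0$ for all but finitely many admissible $\chi\in X_S$.*

*The same holds over any CM field if the primes $P\in S$ have distinct residue characteristics $p$ and satisfy $F_P=\mathbb Q_p$.*

There is no hypothesis on the level, the class number, the splitting of $S$, or the local type of $\pi$ at $S$.

**Theorem 2.** *Let $K/F$ and $S$ be arbitrary and let $m\ge1$. Suppose that $\pi$ is tempered at all finite places, which holds if $\pi$ has weight $k$. For all but finitely many admissible $\chi\in X_S$, of conductor $\mathfrak c$ say, there is $\nu\in X_{\mathfrak c}$ such that $\chi\nu^m$ has conductor $\mathfrak c$ and*
$$L(1/2,\pi\otimes\chi\nu^m)\neq0 .$$

If $m$ kills the torsion subgroup of $G_S$, then $\chi\nu^m$ and $\chi$ have the same tame part. So Theorem 2 extends the Cornut–Vatsal theorem on central values to forms without self-duality.

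In the next theorem, $\Omega$ is the period recalled in §2.

**Theorem 3.** *Let $K$ be imaginary quadratic and $p$ any prime. Let $\pi$ have weight $2$ and not be conjugate self-dual. For all but finitely many primes $\ell$, and every prime $\mathfrak l\mid\ell$ of $\overline{\mathbb Q}$, there is an arithmetic progression of $n$ along which $L(1/2,\pi\otimes\chi)/\Omega$ is an $\mathfrak l$-adic unit for a positive proportion of the $\chi$ of conductor $p^n$.*

**Corollary 4.** *Let $K$ be imaginary quadratic, and let $K_S$ be the extension cut out by $X_S$.*

*(a) Let $E/K$ be a modular elliptic curve without CM that is not $K$-isogenous to its conjugate. Then $L(E,\chi,1)\ne0$ for all but finitely many $\chi\in X_S$.*

*(b) Let $E/\mathbb Q$ have no CM. Let $K'/K$ be finite abelian, and let $K''$ be its largest subextension contained in a ring class field. Then $E(K'K_S)/E(K''K_S)$ has finite rank.*

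Modularity in (a) is known for many $K$ [CN] and has been announced for all $K$ [OA].

In towers of higher $\mathbb Z_p$-rank we prove Theorem 2, and not the "all but finitely many" statement. Theorem 3 does not prescribe the tame part of $\chi$.

### Related work and method

Namikawa [Na] proves two facts about the Harris–Soudry–Taylor theta lift of a Bianchi form $\pi$ to $\mathrm{GSp}_4$.

1. Its Bessel periods for the field $K$ itself are the values $L(1/2,\pi\otimes\chi)$, rather than square roots of $L$-values. Hence the finite Fourier transform of $\chi\mapsto L(1/2,\pi\otimes\chi)$ consists of Fourier coefficients of the lift.
2. Its Petersson norm is a multiple of the Asai value $L(1,\mathrm{As}\,\pi)$, which is never zero.

He uses the $L$-values to study the lift. The Asai value also appears in the main term of our first moment (Proposition 5.1). Coefficients lying in one Fourier–Jacobi coefficient of the lift should obey a linear recurrence, and this leads to Theorem 3. We prove the recurrence directly on $\mathrm{GL}_2$, which avoids the local hypotheses of [Na].

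The error term is bounded by a sieve, using the fact that Hecke eigenvalues have mean absolute value less than $1$ [EMS]. This technique comes from Erdős, Shiu, Nair–Tenenbaum and Holowinsky [Ho]. It is applied to related lattice sums in [BBK] and [BM]. Galois averaging is due to Rohrlich, and twisted first moments were used by Luo–Ramakrishnan.

## 2. Standard inputs

Write $L(s,\pi)=\sum\lambda(\mathfrak a)N\mathfrak a^{-s}$. The letter $P$ denotes a prime of $F$, of norm $q=N_FP$, and $\mathfrak P$ denotes a prime of $K$. We write $\tau$ for the divisor function on ideals. For $\alpha\in K$, let $|\alpha|$ be its largest absolute value under a complex embedding. Implied constants may depend on $K,\pi,S,m$.

We assume from now on that $\pi$ is tempered at all finite places, so that $|\lambda|\le\tau$. For weight $k$ this is [BCGNT, Theorem A].

**Rationality** [Hi, Theorem 8.1]. If $\pi$ has weight $k$, there are $\Omega\in\mathbb C^\times$ and a number field $k_\pi$ such that $L^{\rm alg}(\chi)=L(1/2,\pi\otimes\chi)/\Omega$ is algebraic for ring class characters $\chi$, and
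$$\sigma L^{\rm alg}(\chi)=L^{\rm alg}(\chi^\sigma)\qquad(\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/k_\pi)).\tag{2.1}$$
The usual Gauss sum equals $\pm N_F\mathfrak c$ here and has been omitted. In the setting of Theorem 3, the numbers $L^{\rm alg}(\chi)$, $\chi\in X_{\{p\}}$, are integral outside a fixed finite set of primes. This follows from Birch's formula and the finite generation of modular symbols; see also [Kw].

**Lemma 2.1** (cf. [EMS]). $\displaystyle\sum_{N\mathfrak P\le z}\frac{|\lambda(\mathfrak P)|-1}{N\mathfrak P}\le-\frac1{18}\log\log z+O(1).$

*Proof.* For $0\le x\le2$ and $u=x^2-1$ we have
$$x-1=\frac u2-\frac{(x-1)^2}2\le\frac u2-\frac{u^2}{18}.$$
At an unramified prime, $u(\mathfrak P)=|\lambda(\mathfrak P)|^2-1$ is the Hecke eigenvalue of the adjoint lift of $\pi$ [GJ]. At $s=1$, the function $L(s,\pi\times\pi^\vee)$ has a simple pole and $L(s,\mathrm{Ad}\,\pi\times\mathrm{Ad}\,\pi)$ has a pole [JS]. Take logarithms at $s=1+1/\log z$. Since $u$ is bounded, this gives
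$$\sum_{N\mathfrak P\le z}\frac{u(\mathfrak P)}{N\mathfrak P}=O(1),\qquad\sum_{N\mathfrak P\le z}\frac{u(\mathfrak P)^2}{N\mathfrak P}\ge\log\log z-O(1).\qquad∎$$

Let $T\supset S$ be a finite set of primes of $F$ containing those at which $K$ or $\pi$ ramifies. Comparing Euler factors gives Asai's identity
$$D^T(s):=\sum_{\mathfrak m\subset\mathcal O_F,\ (\mathfrak m,T)=1}\frac{\lambda(\mathfrak m\mathcal O)}{N_F\mathfrak m^{s}}=\frac{L^T(s,\mathrm{As}\,\pi)}{L^T(2s,\omega|_{\mathbb A_F^\times})}.$$

**Lemma 2.2.** *There is $r\in\{0,1\}$ such that $(s-1)^rD^T(s)$ is holomorphic and polynomially bounded on $\Re s\ge3/4$, and is nonzero at $s=1$.*

*Proof.* By [Ra, Theorem D] and [Kr], $\mathrm{As}\,\pi$ is an isobaric automorphic representation of $\mathrm{GL}_4(\mathbb A_F)$. Its cuspidal constituents are unitary, by temperedness. So its $L$-function has polynomial growth in strips, and in our half-plane it can have poles only on $\Re s=1$. Neither it nor its twist by $\eta_{K/F}$ vanishes on that line [JS]. Moreover,
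$$L^T(s,\pi\times\pi^c)=L^T(s,\mathrm{As}\,\pi)\,L^T(s,\mathrm{As}\,\pi\otimes\eta_{K/F}).$$
Hence a pole at $1+it$ is simple and forces $\pi^c\cong\pi^\vee\otimes|\cdot|^{-it}$. Since $\omega$ has finite order, $t=0$. ∎

## 3. A sieve bound along lines

**Lemma 3.1.** *Fix a multiplicative function $g$ on ideals of $\mathcal O$ with $0\le g\le\tau$ and $g(\mathfrak P)=|\lambda(\mathfrak P)|$ for all but finitely many $\mathfrak P$. Let $H$ be large. Let $\alpha,e\in\mathcal O$ be linearly independent over $F$, with $|\alpha|,|e|\le H^7$, and put $\mathfrak g=(\alpha,e)$. Then*
$$\sum_{x\in\mathcal O_F,\ |x|\le H}g\big((\alpha+xe)\big)\ll\tau(\mathfrak g)H^d(\log H)^{-1/19}.$$

*Proof.* Put $\beta=\alpha\bar e-\bar\alpha e\ne0$. It is unchanged when $\alpha$ is replaced by $\alpha+xe$.

Call $P$ *bad* if some $\mathfrak P\mid P$ divides $\beta e$, is ramified over $F$, or has $g(\mathfrak P)\ne|\lambda(\mathfrak P)|$. There are $O(\log H)$ bad primes, so
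$$\sum_{P\text{ bad}}1/q\ll\log\log\log H.\tag{3.1}$$
Let $g_1$ be the multiplicative function equal to $\tau$ above bad primes and to $g$ elsewhere. Put $\mathfrak a_x=(\alpha+xe)\mathfrak g^{-1}$. Then $g((\alpha+xe))\le\tau(\mathfrak g)g_1(\mathfrak a_x)$. Writing $\mathbb E$ for the average over $x$, we must bound $\mathbb E\,g_1(\mathfrak a_x)$.

*Step 1: densities.* The ideal $\mathfrak a_x$ is prime to $e\mathfrak g^{-1}$. Therefore $\{x:\mathfrak d\mid\mathfrak a_x\}$ is either empty or a single class modulo $\mathfrak d\cap\mathcal O_F$. Let $\rho(\mathfrak d)$ be its density, which is multiplicative over the primes of $F$. The set is periodic modulo the integer $N\mathfrak d$, so
$$\mathbb E\,1_{\mathfrak d\mid\mathfrak a_x}=\rho(\mathfrak d)+O(N\mathfrak d/H).$$
Put $\Delta=H^{1/10}$. Summed over $N\mathfrak d\le\Delta^2$ with any fixed power of $\tau$ as weight, these errors contribute $O(H^{-1/2})$.

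At most $2j+1$ ideals $\mathfrak d$ have $\mathfrak d\cap\mathcal O_F=P^j$. They satisfy $\rho(\mathfrak d)\le q^{-j}$, $N\mathfrak d\le q^{2j}$ and $\tau(\mathfrak d)\le(j+1)^2$. Hence, uniformly for $0\le\sigma\le1/8$,
$$\sum_{\mathfrak d\mid P^\infty}\tau(\mathfrak d)^A\rho(\mathfrak d)N\mathfrak d^\sigma=1+O_A(q^{2\sigma-1}).\tag{3.2}$$

*Step 2: a crude moment.* We use an argument of van der Corput and Landreau. Since $N\mathfrak a_x\le\Delta^{O(1)}$, the ideal $\mathfrak a_x$ is a product of $O(1)$ primes and $O(1)$ ideals of norm at most $\Delta$. To see this, start from the prime factorization and merge two factors whenever their product has norm at most $\Delta$. It follows that
$$\tau(\mathfrak a_x)^4\ll\sum_{\mathfrak d\mid\mathfrak a_x,\ N\mathfrak d\le\Delta}\tau(\mathfrak d)^{O(1)}.$$
By Step 1,
$$\mathbb E\,\tau(\mathfrak a_x)^4\ll(\log H)^{O(1)}.\tag{3.3}$$

*Step 3: large primes.* Fix a small $\kappa>0$ and put $z=\Delta^{1/(\kappa\log\log H)}$. Call an ideal *smooth* if it is supported above primes with $q\le z$. Let $\mathfrak s_x$ be the smooth part of $\mathfrak a_x$. The remaining part has $O(\kappa\log\log H)$ prime factors, counted with multiplicity. So
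$$g_1(\mathfrak a_x)\le(\log H)^{O(\kappa)}g_1(\mathfrak s_x).\tag{3.4}$$

Take $\sigma=B/\log z$ with $B$ fixed. Then $\sum_{q\le z}q^{2\sigma-1}\le\log\log z+O_B(1)$ and $\Delta^{-\sigma}=(\log H)^{-\kappa B}$. Rankin's trick and (3.2), with $B$ large, give
$$\sum_{\mathfrak d\text{ smooth},\ N\mathfrak d>\Delta}\tau(\mathfrak d)\rho(\mathfrak d)\ll_{A,\kappa}(\log H)^{-A}\quad\text{for every }A.\tag{3.5}$$
If $N\mathfrak s_x>\Delta$, then $\mathfrak a_x$ has a smooth divisor with norm in $(\Delta,\Delta^2]$. By (3.5) and Step 1, this event has probability $\ll_A(\log H)^{-A}$.

*Step 4: small primes.* Write $g_1(\mathfrak s_x)=\sum_{\mathfrak d\mid\mathfrak s_x}h(\mathfrak d)$, where $h=\mu*g_1$ and $|h|\le\tau$. The terms with $N\mathfrak d>\Delta$ total at most $\tau(\mathfrak a_x)^2\,1_{N\mathfrak s_x>\Delta}$. Their mean is $O(1/\log H)$, by Cauchy–Schwarz, (3.3) and Step 3. Applying Step 1 and (3.5) to the other terms gives
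$$\mathbb E\,g_1(\mathfrak s_x)=\prod_{q\le z}m_P+O(1/\log H),\qquad m_P=\sum_{\mathfrak d\mid P^\infty}h(\mathfrak d)\rho(\mathfrak d).$$

We always have $m_P=1+O(1/q)$. If $P$ is not bad, then $P\mathcal O\nmid\alpha+xe$, since otherwise $P\mathcal O\mid\beta$. So $m_P=1$ for good inert $P$. For good split $P$ we have $\rho(\mathfrak P)=\rho(\bar{\mathfrak P})=1/q$, and therefore
$$m_P=1+\frac{|\lambda(\mathfrak P)|+|\lambda(\bar{\mathfrak P})|-2}{q}+O(q^{-2}).$$
By Lemma 2.1 and (3.1), the product is $\ll(\log H)^{-1/18}(\log\log H)^{O(1)}$. Now take $\kappa$ small enough in (3.4). ∎

## 4. Ideals in a ring class

Let $\mathcal I$ be the group of fractional ideals of $K$ prime to $S$, modulo those extended from $F$. We call its elements *rays*.

Each ray contains a unique integral ideal $\mathfrak e$ divisible by no prime of $F$, and we identify the ray with $\mathfrak e$. The integral ideals on it are the $\mathfrak m\mathfrak e$ with $\mathfrak m\subset\mathcal O_F$ prime to $S$. The torsion subgroup $\mathcal R$ of $\mathcal I$ is generated by the ramified primes outside $S$. It is finite and killed by $2$.

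From now on $\mathfrak c$ has support exactly $S$, and $Q=N_F\mathfrak c$ is large. There is a natural surjection $\mathcal I\to G_{\mathfrak c}$.

**Proposition 4.1.** *Every class $C\in G_{\mathfrak c}$ contains a ray $\mathfrak e_C$ with the following property. Let $\mathcal A(X)$ be the set of integral ideals in $C$, prime to $S$ and of norm at most $X$, that do not lie on $\mathfrak e_C$. Then*
$$\#\mathcal A(X)\ll X/Q\qquad(X\ge1),\tag{4.1}$$
$$\sum_{\mathfrak a\in\mathcal A(X)}|\lambda(\mathfrak a)|\ll\frac XQ(\log Q)^{-1/20}\qquad(Q^{3/2}\le X\le Q^3).\tag{4.2}$$

*Proof.* *Passing to a lattice.* Fix integral representatives, prime to $S$, of the ideal classes of $K$ and of $F$. Choose an integral $\mathfrak a_0\in C$ and a representative $\mathfrak j$ for $K$ with $\mathfrak a_0\mathfrak j=(u)$.

By the definition of $G_{\mathfrak c}$, every integral $\mathfrak a\in C$ has the form $\mathfrak a_0\gamma\mathfrak m$. Here $\gamma\in K^\times$ is a unit of $\mathcal O_{\mathfrak c}$ locally at $S$, and $\mathfrak m$ is a fractional ideal of $F$ prime to $S$. Choose a representative $\mathfrak m'$ for $F$ with $\mathfrak m\mathfrak m'$ principal. We obtain
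$$\mathfrak a\mathfrak j\mathfrak m'=(\alpha),\qquad\alpha\in\Lambda:=u\mathcal O_F+\mathfrak c\mathcal O,\qquad[\mathcal O:\Lambda]=Q.$$
If $N\mathfrak a\le X$, then after multiplying by a unit of $F$ we have $|\alpha|\le R$, where $R\asymp X^{1/2d}$.

Each $\alpha$ is prime to $S$ and arises from $O(1)$ ideals $\mathfrak a$. Also $|\lambda(\mathfrak a)|\le g((\alpha))$, where $g$ is the multiplicative function equal to $\tau$ at primes dividing a representative and to $|\lambda|$ elsewhere.

Let $e\in\Lambda\setminus\{0\}$ minimize $|e|$. Minkowski's theorem gives $|e|\ll Q^{1/2d}$. Since $e$ is minimal among its unit multiples, all its archimedean absolute values are $\asymp|e|$. We also have $[\Lambda\cap Fe:\mathcal O_Fe]\ll1$, for otherwise Minkowski's theorem would give a nonzero $xe\in\Lambda$ with $|x|<1$.

The ideals $\mathfrak a$ with $\alpha\in Fe$ lie on one ray, which we take as $\mathfrak e_C$. If there are none, take any ray in $C$.

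*Counting lines.* Group the remaining $\alpha$ into lines $\alpha_0+\mathcal O_Fe$, taking $\alpha_0$ to be one of these $\alpha$. The ideal $\mathfrak g=(\alpha_0,e)$ is prime to $S$.

Fix $\delta\in\mathcal O\setminus\{0\}$ with $\bar\delta=-\delta$, and put
$$b=\delta(\alpha_0\bar e-\bar\alpha_0e)\in\mathcal O_F\setminus\{0\}.$$
Each value of $b$ comes from $O(1)$ lines, and $|b|\ll R|e|$. Modulo $\mathfrak c$, both $\alpha_0$ and $e$ are $\mathcal O_F$-multiples of $u$, so $b\in\mathfrak c$. If $\mathfrak h\mid\mathfrak g$, then in fact $b\in\mathfrak cN_{K/F}\mathfrak h$.

Distinct elements of an ideal $\mathfrak f\subset\mathcal O_F$ are at distance at least $(N_F\mathfrak f)^{1/d}$. So for every $y>0$, the ideal has $O(y^d/N_F\mathfrak f)$ nonzero elements of size at most $y$. Hence
$$\#\{\text{lines with }\mathfrak h\mid\mathfrak g\}\ll\frac{(R|e|)^d}{Q\,N\mathfrak h}.\tag{4.3}$$

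If any line occurs, then $R\ge|e|$. On each line we need only the points $\alpha_0+xe$ with $|x|\le H$, where $H\asymp R/|e|$. There are $O(H^d)$ of them, so (4.3) with $\mathfrak h=\mathcal O$ proves (4.1).

In the range of (4.2) we have $H\gg Q^{1/4d}$ and $R\ll H^6$, so Lemma 3.1 applies to each line. Writing $\tau(\mathfrak g)=\sum_{\mathfrak h\mid\mathfrak g}1$ and using (4.3), we bound the sum in (4.2) by
$$\ll\frac XQ(\log Q)^{-1/19}\sum_{\mathfrak h\mid e}\frac1{N\mathfrak h}.$$
The last sum is $\ll(\log\log Q)^{O(1)}$. ∎

For fixed $X$, the right side of (4.1) tends to zero as $Q\to\infty$. This gives the following.

**Corollary 4.2.** *For large $Q$, a fixed ray equals $\mathfrak e_C$, where $C$ is its class. In particular, two fixed distinct rays eventually have distinct classes.*

## 5. The main term

For a ray $\mathfrak e$, put
$$D_{\mathfrak e}(s)=\sum_{(\mathfrak m,S)=1}\frac{\lambda(\mathfrak m\mathfrak e)}{N_F\mathfrak m^s},\qquad M(\mathfrak e)=N\mathfrak e^{-1/2}\lim_{s\to1}(s-1)^rD_{\mathfrak e}(s).$$
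The series $D_{\mathfrak e}$ differs from $D^T$ only at $T$ and below $\mathfrak e$. On $\Re s\ge3/4$, each such prime changes it by a factor $O(\tau(\mathfrak e_P))$. Lemma 2.2 therefore gives
$$(s-1)^rD_{\mathfrak e}(s)\ll_\epsilon N\mathfrak e^\epsilon(1+|s|)^{O(1)},\qquad M(\mathfrak e)\ll N\mathfrak e^{-1/3}.\tag{5.1}$$

Let $\gamma(s)=L(s,\pi_\infty)$, which is unchanged by finite-order twists. The representation $\pi_\infty$ is unitary, generic and self-dual. So $\gamma$ is real on the real axis and holomorphic for $\Re s\ge1/2-\eta$, for some $0<\eta\le1/8$. Put
$$V(y)=\frac1{2\pi i}\int_{(2)}y^{-u}e^{u^2}\frac{\gamma(1/2+u)}{\gamma(1/2)}\frac{du}u .$$
Then $V$ is real and $V(y)\ll(1+y)^{-2}$.

For $Y\asymp Q^2$, put $\mathcal L=(\frac12\log Y)^r$ and
$$A(C)=\mathcal L^{-1}\sum_{\mathfrak a\in C}\frac{\lambda(\mathfrak a)}{N\mathfrak a^{1/2}}V\Big(\frac{N\mathfrak a}Y\Big),$$
where $\mathfrak a$ runs over integral ideals prime to $S$.

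**Proposition 5.1.** *Uniformly in $C\in G_{\mathfrak c}$,*
$$A(C)=M(\mathfrak e_C)+O\big((\log Q)^{-1/20}\big).$$

*Proof.* Split the ideals off $\mathfrak e_C$ into dyadic ranges $N\mathfrak a\asymp X$. By (4.1) and $|\lambda|\le\tau$, the ranges $X<Q^{3/2}$ and $X>Q^3$ contribute $O(Q^{-1/5})$. By (4.2), the others contribute
$$\ll(\log Q)^{-1/20}\sum_X\frac{X^{1/2}}Q\Big(1+\frac X{Q^2}\Big)^{-2}\ll(\log Q)^{-1/20}.$$
The ray $\mathfrak e=\mathfrak e_C$ contributes
$$\frac{N\mathfrak e^{-1/2}}{2\pi i\,\mathcal L}\int_{(2)}D_{\mathfrak e}(1+2u)\Big(\frac Y{N\mathfrak e}\Big)^ue^{u^2}\frac{\gamma(1/2+u)}{\gamma(1/2)}\frac{du}u .$$
Shift the contour to $\Re u=-\eta$. By (5.1), the residue at $0$ gives $M(\mathfrak e)+O(1/\log Y)$, and the new integral is $O(Y^{-\eta})$. ∎

The two halves of the approximate functional equation both produce main terms, and we must show that they do not cancel. For $a\in\mathbb C^{\mathcal R}$ and $\mathfrak b\in\mathcal I$, put
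$$Z_a(\mathfrak b)=\sum_{\mathfrak r\in\mathcal R}a_{\mathfrak r}M(\mathfrak r\mathfrak b).$$

**Lemma 5.2.** *Let $a\ne0$.*

*(i) The function $Z_a$ is not identically zero.*

*(ii) Suppose that $\pi$ is not conjugate self-dual. Then for all $b\in\mathbb C^{\mathcal R}$ and $\mathfrak n\in\mathcal I$, the function $\mathfrak b\mapsto Z_a(\mathfrak b)+\overline{Z_b(\mathfrak n\mathfrak b^{-1})}$ is not identically zero.*

*Proof.* If $T$ contains the primes below $\mathfrak b$, then
$$M(\mathfrak b)=\Big(\lim_{s\to1}(s-1)^rD^T(s)\Big)\prod_{P\in T\setminus S}z_P(\mathfrak b).\tag{5.2}$$
Here $z_P(\mathfrak b)$ is the sum of $\lambda(\mathfrak a)N\mathfrak a^{-1/2}$ over those $\mathfrak a\mid P^\infty$ that lie on the ray of the $P$-part of $\mathfrak b$. The first factor is nonzero by Lemma 2.2.

For split $P$, the factor $z_P$ depends only on $j=v_{\mathfrak P}(\mathfrak b)-v_{\bar{\mathfrak P}}(\mathfrak b)$. On $|x|=1$ we have
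$$L_P(x):=\sum_{j\in\mathbb Z}z_P(j)x^j=\prod_{i=1}^2\big(1-\alpha_ixq^{-1/2}\big)^{-1}\big(1-\alpha_i'x^{-1}q^{-1/2}\big)^{-1},$$
where $\alpha_i$ and $\alpha_i'$ are the local roots of $\pi$ at $\mathfrak P$ and $\bar{\mathfrak P}$.

(i) Suppose first that $a$ is a character of $\mathcal R$. Then $Z_a$ factors as in (5.2). Its factor at a nonsplit prime is $\sum_j(\pm1)^j\lambda(\mathfrak P^j)N\mathfrak P^{-j/2}$. This is a value of an Euler factor, so it is nonzero. At each split $P\in T\setminus S$ we can choose $j$ with $z_P(j)\ne0$. Hence $Z_a\not\equiv0$.

These functions satisfy $Z_a(\mathfrak r\mathfrak b)=a_{\mathfrak r}Z_a(\mathfrak b)$, so they are linearly independent as $a$ runs over the characters of $\mathcal R$. This proves (i) for every $a\neq0$.

(ii) Fix $\mathfrak b_0$ with $Z_a(\mathfrak b_0)\ne0$. For all but finitely many split $P$, formula (5.2) gives
$$Z_a(\mathfrak b_0\mathfrak P^j)=c_Pz_P(j),\qquad Z_b(\mathfrak n\mathfrak b_0^{-1}\mathfrak P^{-j})=c_P'z_P(-j),$$
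with $c_P\ne0$. Suppose that the function in (ii) vanishes identically. Then $L_P(x)$ is a constant multiple of $\overline{L_P(x)}$ on $|x|=1$. Continue both sides as rational functions and compare their poles in $|x|>1$. This gives $\{\alpha_1,\alpha_2\}=\{\overline{\alpha_1'},\overline{\alpha_2'}\}$.

Thus $\lambda(\bar{\mathfrak P})=\overline{\lambda(\mathfrak P)}$ for almost all split primes. Consequently
$$\sum_{\mathfrak P}\frac{\lambda(\mathfrak P)\lambda(\bar{\mathfrak P})}{N\mathfrak P^s}=\sum_{\mathfrak P}\frac{|\lambda(\mathfrak P)|^2}{N\mathfrak P^s}+O(1)\longrightarrow+\infty\qquad(s\to1^+).$$
So $L(s,\pi\times\pi^c)$ has a pole at $1$, and $\pi^c\cong\pi^\vee$ by [JS]. This is a contradiction. ∎

## 6. The first moment and Theorem 2

We may replace $m$ by a multiple. So assume that $m$ is even and lies in $\mathfrak P\cdot\mathrm{cond}(\omega_{\mathfrak P})$ for every $\mathfrak P$ above $S$. We write $\mathfrak c\to\infty$ to mean that $v_P(\mathfrak c)\to\infty$ for every $P\in S$.

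**Lemma 6.1.** *There are an ideal $\mathfrak n$ prime to $S$ and a constant $c_\pi>0$ such that the following hold for $\chi$ of conductor $\mathfrak c$, once all $v_P(\mathfrak c)$ are large.*

*(i) Every member of the coset $\chi X_{\mathfrak c}^m$ has conductor $\mathfrak c$.*

*(ii) The Euler factors of $\pi\otimes\chi$ above $S$ are trivial, and its completed $L$-function is $Y^s\gamma(s)L(s,\pi\otimes\chi)$ with $Y=c_\pi Q^2$.*

*(iii) We have $\varepsilon(1/2,\pi\otimes\chi)=w(\chi)\chi(\mathfrak n)$, where $|w|=1$ and $w$ is constant on the coset. If $\pi$ is conjugate self-dual, the root number itself is constant on the coset.*

*Proof.* Use a conjugation-invariant additive character $\psi$ of $\mathbb A_K/K$. Let $\mathfrak P$ lie above $S$, and put $n=v_{\mathfrak P}(\mathfrak c\mathcal O)$. For $\nu\in X_{\mathfrak c}$, choose $y(\nu)$ such that
$$\nu_{\mathfrak P}(1+x)=\psi_{\mathfrak P}(y(\nu)x)\qquad\text{for }v_{\mathfrak P}(x)\ge n/2 .$$
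The valuation of $y(\nu)$ is smallest exactly when $\nu_{\mathfrak P}$ has conductor exponent $n$. We may take
$$y(\chi\nu^m)=y(\chi)+my(\nu)\in y(\chi)(1+m\mathcal O_{\mathfrak P}).\tag{6.1}$$
This proves (i).

By stability under highly ramified twists ([JL, Proposition 3.8] and [De, Lemme 4.16]), the local $L$-factor is $1$ and
$$\varepsilon(s,\pi_{\mathfrak P}\otimes\chi_{\mathfrak P})=\varepsilon(s,\omega_{\mathfrak P}\chi_{\mathfrak P})\,\varepsilon(s,\chi_{\mathfrak P})=\omega_{\mathfrak P}(y(\chi))^{-1}\varepsilon(s,\chi_{\mathfrak P})^2 .$$
This proves (ii).

Put $e_P(\chi)=\prod_{\mathfrak P\mid P}\varepsilon(1/2,\chi_{\mathfrak P})$. Since $\chi^c=\chi^{-1}$, we have
$$e_P(\chi)^2=e_P(\chi)e_P(\chi^{-1})=\chi_P(-1)=1 .$$
By (6.1), the product of the root numbers above $S$ is therefore constant on the coset.

Away from $S$ the twist is unramified. It multiplies the root number by $\chi(\mathfrak n)$, where $\mathfrak n$ is the prime-to-$S$ part of $\mathrm{cond}(\pi)\,\mathrm{cond}(\psi)^{-2}$. In the conjugate self-dual case $\bar{\mathfrak n}=\mathfrak n$, so $\nu(\mathfrak n)^2=1$ and $\nu^m(\mathfrak n)=1$. ∎

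The approximate functional equation [IK, Theorem 5.3] now reads
$$\mathcal L^{-1}L(1/2,\pi\otimes\chi)=\Phi(\chi)+w(\chi)\chi(\mathfrak n)\overline{\Phi(\chi)},\qquad\Phi(\chi)=\sum_{C\in G_{\mathfrak c}}\chi(C)A(C).\tag{6.2}$$

**Proposition 6.2.** *Let $\mathfrak c\to\infty$ along a sequence. For each $\mathfrak c$, let $\mathcal F_{\mathfrak c}$ be a nonempty union of cosets of $X_{\mathfrak c}^m$, consisting of admissible characters of conductor $\mathfrak c$. Then for some fixed $\mathfrak b\in\mathcal I$, the average*
$$\frac1{\mathcal L\,|\mathcal F_{\mathfrak c}|}\sum_{\chi\in\mathcal F_{\mathfrak c}}\chi(\mathfrak b)^{-1}L(1/2,\pi\otimes\chi)$$
*has a nonzero limit along a subsequence.*

*Proof.* Fix any $\mathfrak b$. By orthogonality, the average of $\chi'(\mathfrak b)^{-1}\Phi(\chi')$ over $\chi'\in\chi X_{\mathfrak c}^m$ is
$$\sum_{t\in G_{\mathfrak c}[m]}\chi(t)A(t\mathfrak b).\tag{6.3}$$
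The number of terms is bounded, because $G_S$ is topologically finitely generated.

By Corollary 4.2, $\mathcal R$ eventually embeds in $G_{\mathfrak c}[m]$. By Proposition 5.1, its elements contribute $\sum_{\mathfrak r}\chi(\mathfrak r)M(\mathfrak r\mathfrak b)+o(1)$.

Now suppose that $t\in G_{\mathfrak c}[m]$ and that $\mathfrak e=\mathfrak e_{t\mathfrak b}$ has norm at most a fixed $B$. The ray $(\mathfrak e\mathfrak b^{-1})^m$ has trivial class and belongs to a fixed finite set. For large $Q$ it is trivial, by Corollary 4.2, and so $t\in\mathcal R$. By Proposition 5.1 and (5.1), each $t\notin\mathcal R$ therefore contributes $O(B^{-1/3})+o(1)$. Since $B$ is arbitrary, (6.3) equals
$$\sum_{\mathfrak r\in\mathcal R}\chi(\mathfrak r)M(\mathfrak r\mathfrak b)+o(1),$$
uniformly in $\chi$.

Pass to a subsequence on which the averages of $\chi(\mathfrak r)$ and $\overline{w(\chi)}\chi(\mathfrak r)$ over $\mathcal F_{\mathfrak c}$ converge, to $a_{\mathfrak r}$ and $b_{\mathfrak r}$ respectively. Note that $a_1=1$. By (6.2), for every $\mathfrak b$ the average in the proposition tends to
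$$Z_a(\mathfrak b)+\overline{Z_b(\mathfrak n\mathfrak b^{-1})}.$$
If $\pi$ is not conjugate self-dual, Lemma 5.2(ii) finishes the proof.

Otherwise $\overline{\lambda(\mathfrak a)\chi(\mathfrak a)}=\lambda(\bar{\mathfrak a})\chi(\bar{\mathfrak a})$, so $\Phi(\chi)$ is real. The root number is $1$ by admissibility. The limit is then $2Z_a(\mathfrak b)$, and Lemma 5.2(i) applies. ∎

*Proof of Theorem 2.* Suppose that there are infinitely many counterexamples $\chi_i$. Pass to a subsequence such that, at each $P\in S$, either the conductor exponent tends to infinity or the restriction of $\chi_i$ to the local units is constant. Let $S'$ be the set of primes of the first kind. It is nonempty, since each $X_{\mathfrak c}$ is finite.

Replace $(\pi,\chi_i,S)$ by $(\pi\otimes\chi_1,\chi_i\chi_1^{-1},S')$. This preserves the hypotheses and admissibility, and for large $i$ we still have counterexamples. Their conductors $\mathfrak c_i$ now tend to infinity in the sense above.

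Enlarge $m$ as at the start of this section. By Lemma 6.1, the cosets $\chi_iX_{\mathfrak c_i}^m$ satisfy the hypotheses of Proposition 6.2. All central values on them vanish, which contradicts that proposition. ∎

## 7. Theorem 1 and Corollary 4

*Proof of Theorem 1.* Let $\chi\in X_S$ have conductor $\mathfrak c=\prod P^{n_P}$. Since $F_P=\mathbb Q_p$, the logarithm gives compatible isomorphisms
$$(1+p^n\mathcal O_P)/(1+p^n\mathbb Z_p)\cong p^n\mathbb Z_p\qquad(n\ge2).$$
So $p^{n_P-2}$ divides the order of $\chi$ whenever $n_P\ge2$. The residue characteristics are distinct, and $|G_{\mathfrak c}|\ll N_F\mathfrak c$. Hence $[X_{\mathfrak c}:\langle\chi\rangle]\le B$ for some integer $B$ independent of $\chi$.

Only finitely many primes divide any of the orders $|G_{\mathfrak c}|$. Choose $m_1$ divisible by all of them, with $k_\pi\cap\mathbb Q^{\rm ab}\subset\mathbb Q(\mu_{m_1})$, and put $m=B!\,m_1$. For $\nu\in X_{\mathfrak c}$ we then have $\chi\nu^m=\chi^{1+jm_1}$ for some $j$. By the choice of $m_1$, this equals $\chi^\sigma$ for some $\sigma\in\mathrm{Gal}(\overline{\mathbb Q}/k_\pi)$. Theorem 2 and (2.1) now give the result. ∎

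*Proof of Corollary 4.* In (a), the representation attached to $E$ is not conjugate self-dual, by Faltings's isogeny theorem. So Theorem 1 applies, and every $\chi$ is admissible.

For (b), let $\pi$ be the base change to $K$ of the representation attached to $E$. Let $\psi$ be a character of $\mathrm{Gal}(K'/K)$. If $\pi\otimes\psi$ is conjugate self-dual, then $\pi\cong\pi\otimes\psi\psi^c$. Since $E$ has no CM, this forces $\psi\psi^c=1$. So $\psi|_{\mathbb A_{\mathbb Q}^\times}$ is $1$ or $\eta_{K/\mathbb Q}$. The second is impossible because $\psi_\infty=1$. Hence $\psi$ is a ring class character.

A character $\theta$ of $\mathrm{Gal}(K'K_S/K)$ that does not factor through $K''K_S$ has the form $\psi\chi$, where $\chi\in X_S$ and $\psi$ is not a ring class character. Apply Theorem 1 to the finitely many $\pi\otimes\psi$. It gives $L(E/K,\theta^{\pm1},1)\ne0$ for all but finitely many such $\theta$.

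For non-CM $E$ and any finite-order $\theta$, this non-vanishing implies that the $\theta$-part of the Mordell–Weil group, tensored with $\mathbb C$, is zero. This is [BSV, Theorem C], which extends work of Bertolini–Darmon–Rotger and Kings–Loeffler–Zerbes. The finitely many remaining $\theta$-parts are finite-dimensional by the Mordell–Weil theorem. ∎

## 8. A linear recurrence and Theorem 3

Let $K$, $\pi$ and $p$ be as in Theorem 3. For an integral ideal $\mathfrak j$ prime to $p$, put
$$B_n=\sum_{\chi\in X_{p^n}}\chi(\mathfrak j)L^{(p)}(1/2,\pi\otimes\chi)\qquad(n\ge1),$$
where the superscript removes the Euler factors above $p$.

**Lemma 8.1.** *The sequence $B_n$ satisfies a linear recurrence whose characteristic polynomial is monic with integer coefficients.*

*Proof.* Write $\mathcal O=\mathbb Z+\mathbb Z\vartheta$ and $\delta=\vartheta-\bar\vartheta$, so that $\mathrm{Tr}((a+b\vartheta)/\delta)=b$. On hyperbolic space $\mathbb C\times\mathbb R_{>0}$, put
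$$U(z,y)=\sum_{\xi\in\mathfrak j,\ (\xi,p)=1}\lambda(\xi\mathfrak j^{-1})\,yK_1(4\pi|\xi/\delta|y)\,e^{2\pi i\,\mathrm{Tr}(\xi z/\delta)}.$$
By the Fourier expansion of weight two forms [Hi, §6], $dU$ is the harmonic $1$-form attached to a vector in $\pi$. That vector is a translate of the newform with its coefficients at $p$ removed. So $dU$ decays rapidly at every cusp and is invariant under a congruence subgroup of $\mathrm{SL}_2(K)$. It is also invariant under $z\mapsto z+1$.

Restrict to rational cusps. Then
$$\Psi\{x,x'\}=\int_x^{x'}dU\qquad(x,x'\in\mathbb P^1(\mathbb Q))$$
is a classical modular symbol for $\Gamma_1(N_0)$, for some $N_0$ divisible by $p$.

We have $\partial_y(yK_1(ay))=-ayK_0(ay)$. Taking the Mellin transform in $y$ shows that, for $x\in\mathbb Q$, the number $\Psi\{x,\infty\}$ is a fixed nonzero multiple of the value at $s=1/2$ of the continuation of
$$\sum_{\xi\in\mathfrak j,\ (\xi,p)=1}\lambda(\xi\mathfrak j^{-1})N(\xi\mathfrak j^{-1})^{-s}e^{2\pi ix\,\mathrm{Tr}(\xi/\delta)}.$$

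Sum this over $x=t/p^n$ with $t$ modulo $p^n$. The result is $p^n$ times the subsum over $\xi\in\mathcal O_{p^n}$. For such $\xi$, the ideal $\xi\mathfrak j^{-1}$ runs twice through the integral ideals prime to $p$ in the class of $\mathfrak j^{-1}$ in $G_{p^n}$. So the sum equals
$$\frac{2p^n}{|G_{p^n}|}\sum_{\chi\in X_{p^n}}\chi(\mathfrak j)L^{(p)}(s,\pi\otimes\chi).$$
Since $|G_{p^n}|=p^{n-1}|G_p|$, it follows that $B_n$ is a constant multiple of
$$\sum_{t\bmod p^n}\Psi\{t/p^n,\infty\}=(\Psi|U_p^n)\{0,\infty\}.$$
The Hecke operator $U_p$ preserves the lattice of integral symbols in the finite-dimensional space of modular symbols for $\Gamma_1(N_0)$. The lemma follows from the Cayley–Hamilton theorem. ∎

*Proof of Theorem 3.* Apply Proposition 6.2 to the set of all characters of conductor $p^n$. This set is a union of cosets by Lemma 6.1(i). Let $\mathfrak j$ be an integral ideal on the resulting ray $\mathfrak b^{-1}$. For large $n$,
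$$x_n:=\frac{B_n-B_{n-1}}\Omega=\sum_{\mathrm{cond}\,\chi=p^n}\chi(\mathfrak j)L^{\rm alg}(\chi),$$
and $x_n\ne0$ for infinitely many $n$.

By Lemma 8.1, for $n\ge n_0$ the algebraic numbers $x_n$ satisfy a monic integral recurrence with nonzero constant coefficient $c_0$. In particular they lie in one number field. Choose $n_1\ge n_0$ with $x_{n_1}\ne0$.

Exclude the finitely many $\ell$ that divide $pc_0$, or above which $x_{n_1}$ is not a unit or some $L^{\rm alg}(\chi)$ is not integral. Modulo $\mathfrak l$, the recurrence is then given by an invertible matrix over a finite field. So $(x_n\bmod\mathfrak l)_{n\ge n_0}$ is purely periodic, and $x_n$ is a unit along an arithmetic progression through $n_1$. For each $n$ in this progression, $L^{\rm alg}(\chi)$ is a unit for some $\chi$ of conductor $p^n$.

By (2.1), the same holds for the conjugates of $\chi$ under the decomposition group of $\mathfrak l$ over $k_\pi$. This group has open image in $\mathrm{Aut}(\mu_{p^\infty})$, and $p^{n-2}$ divides the order of $\chi$. So there are $\gg_{\mathfrak l}p^n$ such conjugates, among the $O(p^n)$ characters of conductor $p^n$. ∎

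## References

- [BBK] V. Blomer, F. Brumley, I. Khayutin, *The mixing conjecture under GRH*, arXiv:2212.06280.
- [BCGNT] G. Boxer, F. Calegari, T. Gee, J. Newton, J. Thorne, *The Ramanujan and Sato–Tate conjectures for Bianchi modular forms*, Forum Math. Pi 13 (2025).
- [BM] V. Blomer, P. Michel, *The unipotent mixing conjecture*, arXiv:2305.02287.
- [BSV] A. Burungale, M. Sangiovanni Vincentelli, *Theta classes on modular curves and Euler systems II*, arXiv:2612.04472.
- [CN] A. Caraiani, J. Newton, *On the modularity of elliptic curves over imaginary quadratic fields*, arXiv:2301.10509.
- [Co] C. Cornut, *Mazur's conjecture on higher Heegner points*, Invent. Math. 148 (2002).
- [CV] C. Cornut, V. Vatsal, *Nontriviality of Rankin–Selberg L-functions and CM points*, LMS Lecture Notes 320 (2007).
- [De] P. Deligne, *Les constantes des équations fonctionnelles des fonctions L*, Lecture Notes in Math. 349 (1973).
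- [EMS] P. Elliott, C. Moreno, F. Shahidi, *On the absolute value of Ramanujan's τ-function*, Math. Ann. 266 (1984).
- [GJ] S. Gelbart, H. Jacquet, *A relation between automorphic representations of GL(2) and GL(3)*, Ann. Sci. ÉNS 11 (1978).
- [Hi] H. Hida, *On the critical values of L-functions of GL(2) and GL(2)×GL(2)*, Duke Math. J. 74 (1994).
- [Ho] R. Holowinsky, *Sieving for mass equidistribution*, Ann. of Math. 172 (2010).
- [IK] H. Iwaniec, E. Kowalski, *Analytic Number Theory*, AMS, 2004.
- [JL] H. Jacquet, R. Langlands, *Automorphic Forms on GL(2)*, Lecture Notes in Math. 114 (1970).
- [JS] H. Jacquet, J. Shalika, *A non-vanishing theorem for zeta functions of GLₙ*, Invent. Math. 38 (1976); *On Euler products and the classification of automorphic representations I, II*, Amer. J. Math. 103 (1981).
- [Kr] M. Krishnamurthy, *The Asai transfer to GL₄ via the Langlands–Shahidi method*, IMRN (2003).
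- [KS] J. Kwon, H.-S. Sun, *Non-vanishing of special L-values of cusp forms on GL(2) with totally split prime power twists*, arXiv:1811.10976.
- [Kw] J. Kwon, *Automorphic symbols and automorphic L-values of GL(2) over imaginary quadratic fields*, arXiv:2610.11210.
- [Na] K. Namikawa, *Explicit inner product formulas and Bessel period formulas for HST lifts*, arXiv, 2018.
- [OA] OpenAI, *Modularity of elliptic curves over imaginary quadratic fields*, preprint, 2026.
- [Ra] D. Ramakrishnan, *Modularity of solvable Artin representations of GO(4)-type*, IMRN (2002).
- [Ro1] D. Rohrlich, *On L-functions of elliptic curves and anticyclotomic towers*, Invent. Math. 75 (1984).
- [Ro2] D. Rohrlich, *Nonvanishing of L-functions for GL(2)*, Invent. Math. 97 (1989).
- [Va] V. Vatsal, *Uniform distribution of Heegner points*, Invent. Math. 148 (2002).
- [VO] J. Van Order, *Rankin–Selberg L-functions in cyclotomic towers, I and III*, arXiv:1207.1672 and arXiv:1410.4915.
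- [Xu] R. Xu, *Nonvanishing of special L-values of cusp forms on GL(2) with totally split prime power twists: without the class number hypothesis*, arXiv:2610.03976.
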